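\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ce}{\mathrm{C}}
\newcommand{\Ell}[1]{\mathrm{L}^{#1}}
\newcommand{\car}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
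\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Mean}{\operatorname{M}}
\newcommand{\sn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title[Host--Kra factors for finitely generated groups]{The Host--Kra structure theorem for actions of finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Furstenberg--Zimmer theory of compact extensions is available for every acting group, whereas its refinement by Host and Kra has been confined to abelian and nilpotent groups. We prove a Host--Kra structure theorem for all finitely generated groups, amenable or not. An ergodic system has order $k$ if and only if it is a factor of an inverse limit of systems induced, from subgroups of finite index, by the product of a rotation on a compact semisimple Lie group and a $k$-step nilsystem. In particular, the higher Host--Kra factors always collapse to the Kronecker factor precisely when no subgroup of finite index maps onto $\Z$. As an application, every multiple correlation function of commuting actions of a finitely generated group is the sum of a generalized nilsequence and a null function.
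\end{abstract}

\maketitle

\section{Introduction}

Two theorems dominate the structure theory of measure-preserving systems. The first, due to Zimmer \cite{Zim} and Furstenberg \cite{Fur}, says that an extension which is not weakly mixing contains a compact one. It holds for every acting group and every probability space. Edeko, Haase and Kreidler \cite{EHK,HaKr} have explained this generality in functional-analytic terms; see also Jamneshan \cite{Jam}. The second theorem, due to Host and Kra \cite{HK} and in another form to Ziegler \cite{Zie}, is much more precise. Inside the tower of compact extensions it singles out the factors $\cZ_k$ that govern multiple ergodic averages, and it identifies them as inverse limits of $k$-step nilsystems.

The second theorem has not shared the generality of the first. It was extended from $\Z$ to $\Z^d$ by Griesmer \cite{Gri}, and Candela and Szegedy \cite{CS} proved a version for nilpotent groups. Yet the definition of $\cZ_k$ in \cite{HK} uses only relatively independent products, and so it makes sense for any group. For a free group, say, not even $\cZ_2$ seems to have been described. The situation is similar for the multiple correlation functions
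\begin{equation}\label{e.corr}
c(g)=\int f_0(x)\,f_1(T_1^gx)\,f_2(T_1^gT_2^gx)\cdots f_d(T_1^g\cdots T_d^gx)\,d\mu(x)
\end{equation}
of commuting actions $T_1,\dots,T_d$ of a group $G$. For $G=\Z$ they are sums of a nilsequence and a null sequence, by work of Bergelson, Host and Kra \cite{BHK} and of Leng \cite{Len}; see \cite{AH} for polynomial sequences in nilpotent groups. For general amenable $G$ one has convergence and recurrence \cite{BMZ,Aus}, and towers of compact extensions are characteristic \cite{Rob}, but these results give no algebraic description.

In this paper we determine $\cZ_k$ for every finitely generated group. There are three evident sources of systems of finite order: rotations on compact groups, nilsystems, and induction from subgroups of finite index. Our main result, Theorem \ref{t.main}, says that up to inverse limits and factors there is nothing else. Thus, however complicated the group is, everything in $\cZ_k$ beyond the Kronecker factor is accounted for by virtually nilpotent quotients. From this we deduce, in Theorem \ref{t.corr}, the decomposition of \eqref{e.corr} for every finitely generated group, with no amenability or ergodicity assumption.

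\medskip
Here is a plan of the paper. In Section \ref{s.arr} we define the factors $\cZ_k$ and show that, after an extension, $\cZ_k$ is an abelian group extension of $\cZ_{k-1}$ for $k\ge2$. Section \ref{s.ele} introduces the model systems, which we call \emph{elementary}; the facts on nilmanifolds that we need are gathered in Appendix \ref{s.app}. In Section \ref{s.eig} we show that a relative eigenfunction of finite order satisfies a cube relation on a subgroup of finite index (Proposition \ref{p.virtual}) and therefore comes from a continuous line bundle (Proposition \ref{p.bundle}). Section \ref{s.main} identifies these bundles and contains the structure theorem. The last Section \ref{s.cor} treats multiple correlations.

\medskip
We add a few words on what is new and what is borrowed. For non-abelian groups the cube measures are not symmetric in the coordinates, and most face transformations do not preserve them. Hence neither the arguments of \cite{HK} nor the theory of cubic couplings \cite{CS} apply. Moreover, the cube relation of an eigenfunction really can fail on a set of cubes of positive measure. One can force symmetry by building commutators into the cubes, as in \cite{CS,GGY}, but then the non-abelian part of the Kronecker factor, which does contribute to \eqref{e.corr}, is lost. To our knowledge, Theorems \ref{t.main} and \ref{t.corr} are the first results of their kind beyond nilpotent groups.

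Our starting point is the dichotomy for arbitrary groups from \cite{EHK,HaKr}. Asymmetric cubes on compact groups were studied by Szegedy \cite{Sze}, who observed that the higher structure groups are abelian, and related self-joinings occur in \cite{Aus}. The commutator argument in Proposition \ref{p.abelian} is modelled on \cite{HK}. Subdividing a cube in order to make a measurable cocycle continuous is an idea of Antol\'in Camarena and Szegedy \cite{ACS}. Lemma \ref{l.generic} is a form of a theorem of Leibman \cite{Lei2}. In Section \ref{s.cor} we adapt Walsh's reduction \cite{Wal} and Frantzikinakis' use of anti-uniformity \cite{Fra}.

\section{Arrays}\label{s.arr}

In this section we set up the Host--Kra factors for a countable group $G$. A \textbf{$G$-system} is a measure-preserving action on a standard probability space $(X,\mu)$. We identify factors with invariant $\sigma$-algebras and write $\cI=\cI_G$ for the $\sigma$-algebra of invariant sets. By the Alaoglu--Birkhoff theorem, $\E(\cdot\,|\,\cI)$ preserves every closed invariant subspace of $\Ell2$, and
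\[
\|\E(f|\cI)\|_2^2=\Mean_g\langle f,f\circ g\rangle,
\]
where $\Mean$ is the invariant mean on the weakly almost periodic functions.

\begin{definition}
Let $A=A_1\times\dots\times A_m$ with nonempty sets $A_j\subseteq\N_0$. The \textbf{array} of $X$ over $A$ is defined recursively. For $m=0$ it is $X$. For $m\ge1$ it is the relatively independent product over $\cI$ of copies, indexed by $A_m$, of the array over $A_1\times\dots\times A_{m-1}$. These copies are its \textbf{slices}, and $G$ acts diagonally. We write its points as $(x_a)_{a\in A}$ and call $x_0=x_{(0,\dots,0)}$ the \textbf{root}.

If all $A_j=\N_0$ we speak of the \textbf{full $m$-array}. If all $A_j=\{0,1\}$ we obtain the \textbf{cube measure} $\mu^{[m]}$. For $f\in\Ell\infty(X)$ and $m\ge1$ put
\[
\Delta f:=\prod_{\omega\in\{0,1\}^m}f(x_\omega)^{(\omega)},\qquad \sn f_m^{2^m}:=\int\Delta f\,d\mu^{[m]},
\]
where $z^{(\omega)}$ is $z$ if $|\omega|$ is even and $\ol z$ otherwise.
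\end{definition}

Since $\E(\cdot\,|\,\cI)$ preserves factors, a factor map sends arrays to arrays. For the same reason, shrinking the sets $A_j$ yields the smaller array, and the measure is invariant under permutations of each $A_j$. A direction with $|A_j|=1$ may be dropped. The directions themselves cannot be permuted.

In the full array let $\cF_j$ be the $\sigma$-algebra generated by the $x_a$ with $a_j\ne0$. A \textbf{cube} $c$ is a choice of an ordered pair of distinct indices in each direction. The standard cube has all pairs equal to $(0,1)$. A \textbf{cube variable} is a bounded function $\Phi$ on the full array that is invariant under the finite permutations of the indices $\ge2$, in each direction. By permuting indices we can evaluate it at any cube, and we write $\Phi(c)$.

\begin{lemma}\label{l.array}
In the full $m$-array the following assertions hold.
\begin{enumerate}[\upshape(a)]
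\item If $\emptyset\neq J\subseteq\{1,\dots,m\}$ and $b_j$ is $\cF_j$-measurable with $|b_j|\le1$, then
\[ \Bigl|\int f(x_0)\prod_{j\in J}b_j\Bigr|\le\sn f_{|J|}. \]
\item Suppose that $\Phi$ and $\Psi$ depend on the finite subarrays over $A$ and $A'$, where $A_j\cap A_j'=\{0\}$ for all $j$. Then they are conditionally independent given $x_0$. This persists if $\Phi$ and $\Psi$ also involve cube variables, evaluated at cubes inside $A$ and $A'$, respectively.
\item If $\Phi$ is a function of the array of a factor $Y$, then $\E(\Phi|x_0)$ is $Y$-measurable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may suppose that the $b_j$ involve only indices $\le n$. For $t\in(n,n+N]^J$ replace the index $0$ by $t_j$ in each direction $j\in J$. This does not change the integral, and the function arising from $b_j$ does not depend on $t_j$. Average over $t$ and apply the Cauchy--Schwarz inequality once in each $t_j$. This bounds the $2^{|J|}$-th power of the left-hand side by $\sn f_{|J|}^{2^{|J|}}+O(1/N)$.

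(b), (c) It suffices to treat products $\Phi=\bigotimes_{b\in A_m}\Phi_b$ over the slices. The conditional expectation of $\Phi$ on slice $0$ is $\Phi'=\Phi_0\prod_{b\ne0}\E(\Phi_b|\cI)$. It depends only on the array over $A_1\times\dots\times A_{m-1}$, and in (c) only on the array of $Y$. The conditional expectation of $\Phi\Psi$ is $\Phi'\Psi'$. So both claims follow by induction on $m$. A cube variable can be approximated by functions of finitely many indices, and those outside the cube may be chosen freely. This gives the addendum.
\end{proof}

Let $\Phi^{(1)},\Phi^{(2)},\dots$ arise from a function $\Phi$ as in (b) by moving the nonzero indices into pairwise disjoint blocks. Then (b) yields
\begin{equation}\label{e.lln}
\frac1n\sum_{i=1}^n\Phi^{(i)}\longrightarrow\E(\Phi|x_0)\quad\text{in }\Ell2.
\end{equation}
We refer to this as \textbf{averaging over fresh indices}.

\begin{definition}
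The \textbf{Host--Kra factor} $\cZ_k=\cZ_k(X)$ consists of the sets $B$ for which the event $x_0\in B$ lies in $\cF_1\vee\dots\vee\cF_{k+1}$ in the full $(k+1)$-array. The system has \textbf{order $k$} if $\cZ_k$ is the whole $\sigma$-algebra.
\end{definition}

By part (a) of the next lemma, this is the factor of \cite{HK} when $G=\Z$.

\begin{lemma}\label{l.factor}
Let $f\in\Ell\infty(X)$.
\begin{enumerate}[\upshape(a)]
\item $\E(f|\cZ_k)=0$ if and only if $\sn f_{k+1}=0$.
\item If $Y$ is a factor, then $\E(\cdot\,|\,\cZ_k(X))$ restricts to $\E(\cdot\,|\,\cZ_k(Y))$. Hence $\cZ_k(X)$ has order $k$, factors and joinings of systems of order $k$ have order $k$, and $\cZ_k$ commutes with inverse limits.
\item For $k\ge1$ one has $\sn f_k\le\sn f_{k+1}$ and $\sn f_{k+1}^{2^{k+1}}=\Mean_g\sn{f\cdot\ol{f\circ g}}_k^{2^k}$.
\item If $X$ is ergodic, then $x_0$ is independent of each $\cF_j$.
\end{enumerate}
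\end{lemma}

\begin{proof}
(a) One implication is Lemma \ref{l.array}(a). For the other, let $D$ be the conditional expectation of $\prod_{\omega\ne0}f(x_\omega)^{(\omega)}$ on $x_0$. It is $\cZ_k$-measurable by \eqref{e.lln}, and $\int fD=\sn f_{k+1}^{2^{k+1}}$.

Assertion (b) follows from (a) and the inclusion $\cZ_k(Y)\subseteq\cZ_k(X)$. For (c) note that $\sn f_{k+1}^{2^{k+1}}=\|\E(\Delta f|\cI)\|_2^2$, computed with $\mu^{[k]}$. Finally, (d) is Lemma \ref{l.array}(a) with $|J|=1$.
\end{proof}

Suppose that $G$ acts on a compact group $K$ by left translations, through a homomorphism with dense image. The ergodic components of an array are orbits of $K$. By induction, therefore, the array is
\begin{equation}\label{e.rot}
x_a=y_m^{a_m}\cdots y_2^{a_2}\,y_1^{a_1}
\end{equation}
with independent Haar distributed elements $y_j^b\in K$. In particular $x_{00}=x_{10}x_{11}^{-1}x_{01}$, so that $K$ has order $1$.

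Now let $H$ be a normal subgroup of finite index and let $p\colon X\to G/H$ be a factor map. Two indices $b,b'$ in direction $j$ are \textbf{$H$-equivalent} if $y_j^b=y_j^{b'}$ in the array of $G/H$. Let $E_H$ be the event that $0$ and $1$ are $H$-equivalent in every direction. It is invariant, and it says that the standard cube lies in a single fibre of $p$.

\begin{lemma}\label{l.index}
Let $X$ be ergodic.
\begin{enumerate}[\upshape(a)]
\item In the situation above, the $H$-equivalence of $0$ and $1$ in the last direction has probability $[G:H]^{-1}$ given slice $0$. Conditioned on it, slices $0$ and $1$ form the relatively independent square over $\cI_H$. Consequently, $\mu^{[m]}$ conditioned on $E_H$ is the cube measure of the action of $H$.
\item For $k\ge1$ the factor $\cZ_k$ does not change if $G$ is replaced by any subgroup of finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
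In every extension of $G/H$ the map $p$ is independent of $\cI_G$, and $\cI_H=\cI_G\vee\sigma(p)$. This gives (a). In (b) we may pass to the normal core and, by Lemma \ref{l.factor}(b), to an ergodic joining with $G/H$. Then $p$ is $\cZ_k$-measurable for both groups. For a function supported on one fibre of $p$ the two seminorms are proportional by (a).
\end{proof}

We now bring in the Furstenberg--Zimmer theory.

\begin{proposition}\label{p.abelian}
Let $X$ be ergodic and of order $k\ge1$.
\begin{enumerate}[\upshape(a)]
\item $X$ is a compact extension of $\cZ_{k-1}(X)$.
\item If $k\ge2$, then $X$ is a factor of an ergodic system $X'$ of order $k$ which is a compact abelian group extension of $\cZ_{k-1}(X')$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) If $|u|\le1$, then $\sn u_k^{2^k}\le\|\E(u|\cZ_{k-1})\|_2$ by Lemma \ref{l.array}(a). So Lemma \ref{l.factor}(c) gives
\[ \Mean_g\|\E(f\cdot\ol{f\circ g}\,|\,\cZ_{k-1})\|_2^2>0\qquad(0\ne f\in\Ell\infty(X)). \]
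Thus $f\otimes\ol f$ is not orthogonal to the invariant functions of the relatively independent square. By the dichotomy in \cite[Sec.\,8]{EHK} the extension has discrete spectrum, which is the same as being compact \cite[Sec.\,3]{HaKr}.

(b) By the Mackey--Zimmer theorem, $X$ is a factor of an ergodic extension $\hat X$ of $\cZ_{k-1}(X)$ by a compact group $K$; see \cite{Zim,Gla}. The factors $\cZ_k(\hat X)$ and $\cZ_{k-1}(\hat X)$ are intermediate and invariant under $K$. Hence they are quotients of $\hat X$ by closed normal subgroups. So $X':=\cZ_k(\hat X)$ extends $X$, and it is an extension of $Y:=\cZ_{k-1}(X')$ by a compact group $Q$. We show that $Q$ is abelian.

Let $V=\{0,1\}^k$. By Lemma \ref{l.array}(a), the $k$-cube of $X'$ is the $Q^V$-extension of the $k$-cube of $Y$, with Haar measure on the fibres. Consider $\Phi=\bigotimes_{\omega\in V}f_\omega$, where each $f_\omega$ is either $Y$-measurable or orthogonal to $Y$, and both kinds occur. We claim that $\E(\Phi|\cI)=0$.

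Some edge of $V$ has ends of different kinds. So we may suppose that $f_0\perp Y$ and that $f_{e_j}$ is $Y$-measurable, where $e_j$ is the $j$-th unit vector. In the full $(k+1)$-array, the vertices with $a_j=1$ form a full $k$-array. Hence $f_{e_j}(x_{e_j})$ is measurable with respect to $\bigvee_{i\ne j}\cF_i$. So are all vertices of the standard cube other than $0$ and $e_j$. As $\sn{f_0}_k=0$, Lemma \ref{l.array}(a) gives $\int\Phi\otimes\ol\Phi\,d\mu^{[k+1]}=0$, which is the claim.

The claim means that the extension becomes relatively ergodic when any one coordinate of $Q^V$ is omitted. Therefore, over almost every ergodic component of the $k$-cube of $Y$, the Mackey group $M\subseteq Q^V$ projects onto $Q^{V\setminus\{\omega\}}$ for each $\omega$. Let $q,q'\in Q$ and let $\omega,\omega',\omega''\in V$ be distinct. Then $M$ has an element supported on $\{\omega,\omega'\}$ with value $q$ at $\omega$, and one supported on $\{\omega,\omega''\}$ with value $q'$ at $\omega$. Their commutator is supported on $\omega$. Thus $M$ contains the normal subgroup $[Q,Q]^V$, and all invariant functions on the $k$-cube of $X'$ are invariant under it. It follows that $\sn f_{k+1}=0$ whenever $f$ is orthogonal to $X'/\ol{[Q,Q]}$. Since $X'$ has order $k$, the group $[Q,Q]$ is trivial.
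\end{proof}

In particular, $\cZ_1$ is the Kronecker factor.

\section{Elementary Systems}\label{s.ele}

In this section we introduce the model systems and compute their arrays. From now on \emph{all acting groups are finitely generated}.

Let $N=L/\Lambda$, where $L$ is a connected, simply connected nilpotent Lie group with Lie algebra $\fl$ and $\Lambda$ is a lattice. An action of $H$ on $N$ is a \textbf{nilsystem} if each $h\in H$ acts as $x\Lambda\mapsto a_h\theta_h(x)\Lambda$, where $a_h\in L$ and $\theta_h$ is a unipotent automorphism preserving $\Lambda$. Put
\[ \fl_0=\fl_1=\fl,\qquad \fl_{j+1}=[\fl,\fl_j]+\sum_{h\in H}(\theta_h-1)\fl_j\quad(j\ge1). \]
These are rational ideals with $[\fl_i,\fl_j]\subseteq\fl_{i+j}$, and subgroups of finite index in $H$ produce the same ideals. Let $L_j$ be the corresponding subgroups. The nilsystem is \textbf{$k$-step} if $L_{k+1}$ is trivial. In that case $L$ and $H$ generate a $k$-step nilpotent group of transformations of $N$, so this is the usual notion.

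\begin{definition}\label{d.ele}
A \textbf{connected elementary} $H$-system is a product $C\times N$. Here $N$ is an ergodic nilsystem, and $C$ is a compact connected semisimple Lie group on which $H$ acts by left translations through a homomorphism with dense image. Either factor may be a point.

An \textbf{elementary} $G$-system is a system $G\times_H(C\times N)$ induced from a subgroup $H$ of finite index. A \textbf{pro-elementary} system is an ergodic joining of countably many elementary systems; we view it as a topological system on its support. These systems are \textbf{$k$-step} if all nilsystems involved are.
\end{definition}

We shall use repeatedly that
\begin{equation}\label{e.split}
\begin{gathered}
\text{some term of the lower central series of $H$}\\
\text{acts trivially on $N$ and has dense image in $C$.}
\end{gathered}
\end{equation}
This holds because $C$ is perfect.

\begin{lemma}\label{l.ele}
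\begin{enumerate}[\upshape(a)]
\item Elementary systems are minimal and uniquely ergodic. In a finite product of them every orbit closure is elementary, and is $k$-step if the factors are. This is true even if the nilsystems are not assumed to be ergodic. In particular, a pro-elementary system is a minimal inverse limit of elementary systems.
\item Let $\wt H$ act on $C\times N$ as in Definition \ref{d.ele}, with $N$ not necessarily ergodic. Let $C\times N\to W$ be an equivariant finite normal covering, and suppose that $\wt H$ acts on $W$ through a quotient $H$. Then $W$, with any ergodic measure, is a factor of an elementary $H$-system.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A closed subgroup of $C_1\times C_2$ that projects onto both factors has semisimple identity component. Orbit closures in $N_1\times N_2$ are described by (N1) in Appendix \ref{s.app}. So a subgroup of finite index confines a given orbit to a connected elementary system. The latter is minimal and uniquely ergodic by \eqref{e.split} and (N1).

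(b) The kernel $R$ of $\wt H\to H$ acts on $C\times N$ by deck transformations, hence through a finite group. The group induced by $\wt H$ on $N$ is finitely generated and nilpotent, so it has a torsion-free subgroup of finite index. Let $\wt H'$ be the preimage of that subgroup. Then $R\cap\wt H'$ acts trivially on $N$, and its image $D$ in $C$ is finite and normal. So the image $H'$ of $\wt H'$ in $H$ acts on $(C/D)\times N$, which still covers $W$. Lift the measure evenly, take an ergodic component, apply (a), and induce from $H'$ to $H$.
\end{proof}

\begin{proposition}\label{p.conn}
Let $C\times N$ be a connected elementary $H$-system.
\begin{enumerate}[\upshape(a)]
\item Its array over a finite set $A$ is the product of the array \eqref{e.rot} of $C$ and the Haar measure on the connected subnilmanifold $N_A\subseteq N^A$ with Lie algebra
\[ \fl_A=\sum_{J\subseteq\{1,\dots,m\}}\fl_{|J|}\otimes F_J, \]
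where $F_J\subseteq\R^A$ consists of the functions of $(a_j)_{j\in J}$.
\item On every array, $\cI_{H'}=\cI_H$ for each subgroup $H'$ of finite index.
\item Let $\Psi$ be continuous on a finite array containing the standard cube. Its conditional expectation on that cube is continuous. It is the limit of the averages of $\Psi$ obtained by moving the indices $\ge2$ into disjoint blocks.
\item For $k\ge1$ the factor $\cZ_k$ is $C\times(L_{k+1}\backslash N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a), (b) Suppose that (a) holds for $A$. The space $\fd=\sum_J\fl_{|J|+1}\otimes F_J$ is a rational ideal of $\fl_A$, and $H$ acts trivially on the corresponding quotient of $N_A$. Let $\mathfrak s$ be the ideal which Lemma \ref{l.generic} provides for $N_A$. Then $\mathfrak s\subseteq\fd$. Subgroups of finite index act minimally on the diagonal copy of $N$, so $\mathfrak s$ contains $\fl\otimes1$. It also contains $(\theta_h-1)\fl_A$ for all $h$ in a subgroup of finite index. By the definition of $\fl_{j+1}$ we get $\mathfrak s=\fd$.

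In view of \eqref{e.split}, the ergodic components of the array are the products of an orbit of $C$ and an orbit of $\exp\fd$, for $H'$ as well as for $H$. This proves (b) for finite arrays, and hence for all. The next array has Lie algebra $\fl_A\otimes1+\fd\otimes\R^{A_{m+1}}$, which proves (a) by induction.

(c) In \eqref{e.rot} the cube determines the elements $y_j^0,y_j^1$ up to substitutions $y_{j+1}^b\mapsto y_{j+1}^bz^{-1}$, $y_j^b\mapsto zy_j^b$. Such substitutions leave the array unchanged. So conditioning on the cube amounts to integrating out the remaining $y_j^b$, and both claims follow for $C$.

The restriction map from $N_A$ to the cube has a section, induced by sending all indices $\ge2$ to $0$. Hence its fibres are the orbits of the kernel of the corresponding homomorphism, and their Haar measures vary continuously. For two disjoint blocks of indices, an element of the kernel for one block extends, by sending the other block to $0$, to an element which is trivial on the array of the other block. So the two arrays are conditionally independent given the cube. This gives the claim on averages.

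(d) The measure $\mu^{[k+1]}$ is invariant under $L_{k+1}$ acting on a single vertex. So $\cZ_k$ is contained in the stated factor. In that factor the root of a $(k+1)$-cube is determined by the other vertices, by \eqref{e.rot} and (N3).
\end{proof}

Together with Lemmas \ref{l.factor}(b) and \ref{l.index}(b) we obtain the following.

\begin{corollary}\label{c.step}
A $k$-step pro-elementary system has order $k$. If a factor of a pro-elementary system has order $k\ge1$, then it is a factor of a $k$-step pro-elementary system.
\end{corollary}

The arrays of induced systems are less explicit. We need only one of their properties.

\begin{proposition}\label{p.root}
If $Y$ is pro-elementary and $\Phi$ is continuous on a finite array of $Y$, then $\E(\Phi|x_0)\in\Ce(Y)$.
\end{proposition}

\begin{proof}
Call an $H$-system \emph{split} if it is a product $B\times N$ of the following kind. The factor $N$ is a nilsystem, not necessarily ergodic. The factor $B$ is a compact metric probability space, and $H$ acts on it through a dense subgroup of a compact Lie group $C$ with semisimple identity component, which acts continuously. By approximation it suffices to treat $G$-systems $\Omega$ that are finite disjoint unions of split $H$-systems, for some $H$ of finite index. We use induction on the number $m$ of directions; the case $m=0$ is trivial.

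By Lemma \ref{l.generic} and \eqref{e.split} we can shrink $H$ so that it is normal, the groups $C$ are connected, and the ergodic decomposition for $H$ is a continuous map $w\mapsto\lambda_w$. Namely, $\lambda_{(b,x)}$ is the Haar measure on $Cb\times Sx$. Choose representatives $g_\gamma$ for $\gamma\in G/H$ and let $r=|A_1|-1$. Let $\Omega'$ be the support of the distribution of
\[ (w_0,\,g_{\gamma_1}w_1,\dots,g_{\gamma_r}w_r;\ \gamma_1,\dots,\gamma_r). \]
Here $w_0$ is a random point of $\Omega$, the $w_i$ are drawn independently from $\lambda_{w_0}$, and the $\gamma_i$ are independent and uniform. The group $G$ acts diagonally, and by conjugation on the $\gamma_i$.

For fixed $\gamma_1,\dots,\gamma_r$ we see the relative power of $\Omega$ over $\cI_H$, with $H$ acting on the $i$-th coordinate through conjugation by $g_{\gamma_i}^{-1}$. This is again a finite disjoint union of split systems. Forgetting the $\gamma_i$ maps $\Omega'$ onto the array of $\Omega$ over $A_1$. So $\Phi$ lifts to a continuous function on the array of $\Omega'$ over $A_2\times\dots\times A_m$. By induction its conditional expectation on the root in $\Omega'$ is continuous. Integrating out $w_i$ and $\gamma_i$ for $i\ge1$ preserves continuity.
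\end{proof}

\section{Relative Eigenfunctions}\label{s.eig}

In this section we turn measurable eigenfunctions into topological objects. Let $X$ be ergodic and let $Y$ be a factor. A \textbf{relative eigenfunction} over $Y$ is a function $F$ from $X$ to the unit circle $\T$ such that $\sigma_g:=(F\circ g)/F$ is $Y$-measurable for every $g\in G$.

We fix such an $F$ and an $m$ with $\sn F_m>0$. Let $\cY$ be the $\sigma$-algebra of the full $m$-array of $Y$, and let $\rho$ be the cube variable $\Delta F$. If three cubes agree except in one direction, where they have the pairs $(a,b)$, $(b,b')$ and $(a,b')$, we call the third the \textbf{concatenation} of the first two. The variable $\rho$ is multiplicative under concatenation. For $t\ge2$ and $\omega\in\{0,1\}^m$ let $t_\omega$ be the cube with the pairs $(\omega_j,t)$. All vertices involving the index $t$ cancel in the identity
\begin{equation}\label{e.tri}
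\rho=\prod_{\omega\in\{0,1\}^m}\rho(t_\omega)^{(\omega)}.
\end{equation}

\begin{lemma}\label{l.dich}
The function $|\E(\rho|\cY)|$ takes only the values $0$ and $1$.
\end{lemma}

\begin{proof}
We prove this for all monomials in the $F(x_a)^{\pm1}$, by induction on $m$. For $m=0$ the function $\E(F^n|Y)/F^n$ is invariant, hence constant, and hence $0$ or $1$.

Let $\Xi_0,\dots,\Xi_r$ be monomials on the full $m$-array. The subspace $\Xi_b\Ell2(\cY)$ is invariant. The modulus of an invariant element of it is invariant and $\cY$-measurable. So there is an invariant element $u_b=\Xi_b\ol{v_b}$ of maximal support, with $v_b$ being $\cY$-measurable and $|v_b|\in\{0,1\}$. For $\varphi_b\in\Ell\infty(\cY)$ the function $\E(\Xi_b\varphi_b|\cI)$ lies in this subspace. It therefore vanishes where $u_b$ does, and equals $u_b\E(v_b\varphi_b|\cI)$. Consequently, the conditional expectation of $\bigotimes_b\Xi_b$ on the $(m+1)$-array of $Y$ is
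\[ \E\Bigl(\prod_bu_b\Bigm|\cY\Bigr)\cdot\bigotimes_bv_b. \]
Its modulus is $|\E(\prod_b\Xi_b|\cY)|\prod_b|v_b|$, which is $0$ or $1$.
\end{proof}

Call a cube $c$ \textbf{good} where $|\E(\rho(c)|\cY)|=1$. On this $\cY$-measurable event, $\rho(c)$ is a function of the array of $Y$. The event has positive probability because $\sn F_m>0$. For abelian groups the face transformations show that it has probability one. In general this fails, and the following result is the substitute.

\begin{proposition}\label{p.virtual}
\begin{enumerate}[\upshape(a)]
\item Suppose that all finite quotients of $G$ are factors of $Y$. Then there is a normal subgroup $H$ of finite index such that the standard cube is good almost everywhere on $E_H$.
\item If $Y$ is a connected elementary $G$-system, then the standard cube is good almost everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H(n)$ be the intersection of the kernels of all homomorphisms from $G$ to the symmetric group on $n$ letters. It has finite index because $G$ is finitely generated.

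Call an event in the full $j$-array of $Y$ \emph{coherent} if its indicator is a $G$-invariant cube variable which is unchanged by reversing a pair, and if it passes almost surely from two cubes to their concatenation. The event $\cA_m$ that the standard cube is good is coherent.

Suppose that $\cA_j$ is coherent and has positive probability. The slices $w_0,w_1,\dots$ are independent and identically distributed given $\cI$. By the Hewitt--Savage law, $\cA_j$ depends only on $(w_0,w_1)$. The function $q=\PP(\cA_j|w_0)$ is invariant, and we put $\cA_{j-1}=\{q>0\}$. On an ergodic component with $q>0$, the event $\cA_j$ is an invariant relation which is symmetric and transitive almost everywhere. Its sections have measure $q$, and almost any two of them are equal or disjoint. So it is an equivalence relation with $1/q$ classes, which $G$ permutes. If $q\ge1/n$, then $H(n)$ fixes each class. Thus
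\begin{equation}\label{e.star}
\begin{gathered}
\text{on $\{q\ge1/n\}$ the event $\cA_j$ holds almost surely}\\
\text{for the relatively independent square over $\cI_{H(n)}$.}
\end{gathered}
\end{equation}

(b) By Proposition \ref{p.conn}(b) we have $\cI_{H(n)}=\cI$. So $\cA_j$ holds exactly when $w_0\in\cA_{j-1}$, and $\cA_{j-1}$ is coherent. In the end $\PP(\cA_m)=\PP(\cA_0)$, and this is $1$ by ergodicity.

(a) By Lemma \ref{l.index}(a), the square in \eqref{e.star} arises by conditioning on an event of positive probability given $w_0$. Suppose that two $(j-1)$-cubes satisfy $\cA_{j-1}$. For large $n$, both of their extensions by the pair $(0,1)$ satisfy $\cA_j$ on that event. Then so does the extension of their concatenation. Hence $\cA_{j-1}$ is coherent, and again $\PP(\cA_0)=1$.

Now choose $n_1,\dots,n_m$ one after the other. Let $E_j$ be the event that $0$ and $1$ are $H(n_i)$-equivalent in direction $i$ for all $i\le j$. By \eqref{e.star},
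\[ \PP(\cA_j|E_j)\ge\PP(q\ge1/n_j\,|\,E_{j-1}), \]
and the right-hand side tends to $\PP(\cA_{j-1}|E_{j-1})$ as $n_j\to\infty$. So we can achieve $\PP(\cA_m|E_m)>1-2^{-m}$.

Apply \eqref{e.lln} to the invariant events $E_m$ and $E_m\setminus\cA_m$, and pass to a subsequence along which the averages converge almost surely. For each $\omega$, the set of $t$ for which $t_\omega$ satisfies $E_m$ has density $\PP(E_m)$. The subset for which $t_\omega$ is not good has density less than $2^{-m}\PP(E_m)$. If the standard cube satisfies $E_m$, then the first set does not depend on $\omega$. So for some $t$ all the cubes $t_\omega$ are good, and the standard cube is good by \eqref{e.tri}. Take $H=H(\max_jn_j)$.
\end{proof}

For the rest of the section, $Y$ is pro-elementary. The event $E$ is either the whole array or an event $E_H$ defined by a continuous factor map, and we assume that the standard cube is good on $E$. We write $\E_E(\Phi|x_0)=\E(\car_E\Phi|x_0)/\PP(E)$. A \textbf{test function} is a continuous function on a finite array of $Y$. Let $\cL\subseteq\Ell\infty(X)$ be the uniform closure of the space of functions
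\[ f_\psi:=F\cdot\E_E(\psi\ol\rho\,|\,x_0),\qquad\psi\text{ a test function}. \]
This is a $\Ce(Y)$-module contained in $F\cdot\Ell\infty(Y)$.

\begin{proposition}\label{p.bundle}
\begin{enumerate}[\upshape(a)]
\item $\cL$ is $G$-invariant, and $f\ol{f'}\in\Ce(Y)$ for all $f,f'\in\cL$. There are $f_1,\dots,f_r\in\cL$ with $\sum_i|f_i|^2=1$.
\item Let $f_\omega\in\cL$ for $\omega\in\{0,1\}^m$. On $E$, the function $\prod_\omega f_\omega(x_\omega)^{(\omega)}$ is a uniform limit of functions $\Psi^\flat$. Here $\Psi$ is a test function, and $\Psi^\flat$ is the limit of its averages when the indices $\ge2$ are moved into disjoint blocks.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The function $f_\psi\circ g$ is given by the same formula as $f_\psi$, with $\psi$ replaced by $(\psi\circ g)\prod_{\omega\ne0}\ol{\sigma_g(x_\omega)}{}^{(\omega)}$. Each $x_\omega$ with $\omega\neq0$ is independent of $x_0$. So approximating $\sigma_g$ in $\Ell1$ by continuous functions approximates $f_\psi\circ g$ uniformly. This proves invariance. If $|\psi|\le1$, the approximating test functions can be taken bounded by $1$.

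Next, place $\psi$ and $\psi'$ on arrays that share only the root, and let $c,c'$ be the corresponding copies of the standard cube. By Lemma \ref{l.array}(b),
\[ f_\psi\ol{f_{\psi'}}=\PP(E)^{-2}\,\E\bigl(\psi\,\ol{\psi'}\,\car_E(c)\car_E(c')\,\ol{\rho(c)}\rho(c')\bigm|x_0\bigr). \]
Changing $c$ into $c'$ one direction at a time gives $\ol{\rho(c)}\rho(c')=\prod_{j=1}^m\rho(d_j)$, where the cube $d_j$ avoids the index $0$ in direction $j$. It satisfies $E$ if $c$ and $c'$ do. Approximate $(\car_E\rho)(d_j)$ in $\Ell1$ by a test function, bounded by $1$, that also avoids this index. The error is $\cF_j$-measurable, hence independent of $x_0$ by Lemma \ref{l.factor}(d). So $f_\psi\ol{f_{\psi'}}$ is a uniform limit of conditional expectations of test functions. It is continuous by Proposition \ref{p.root}.

Let $0<\varepsilon<1/2$. If $|\psi|\le1$ and $\psi$ is close to $\rho$ in $\Ell1(E)$, then the open set $\{|f_\psi|^2>1-\varepsilon^2\}$ is not empty. By minimality, finitely many of its translates cover $Y$. So there are test functions $\psi_1,\dots,\psi_r$, bounded by $1$, for which the sets $U_i=\{|f_{\psi_i}|^2>1-\varepsilon^2\}$ cover $Y$. Normalizing the $f_{\psi_i}$ gives the last claim.

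(b) On $U_i$ the conditional variance of $\psi_i\ol\rho$ under $\E_E(\cdot\,|\,x_0)$ is at most $1-|f_{\psi_i}|^2<\varepsilon^2$. Let $f\in\cL$ with $|f|\le1$. With a partition of unity $(\chi_i)$ subordinate to $(U_i)$ we have $f=\sum_i\alpha_if_{\psi_i}$, where $\alpha_i=\chi_if/f_{\psi_i}\in\Ce(Y)$. So $\psi=\sum_i\alpha_i(x_0)\psi_i$ satisfies $|\psi|\le2$ and
\begin{equation}\label{e.unif}
\E_E\bigl(|\psi-\rho\cdot(f/F)(x_0)|\bigm|x_0\bigr)\le2\varepsilon\quad\text{almost everywhere}.
\end{equation}
We may suppose that $|f_\omega|\le1$. Choose such a $\psi_\omega$ for each $f_\omega$. Place its root at $\omega$ and its other indices in one common block of indices $\ge2$, the index $1$ going to $t$. Put
\[ \Psi=\PP(E)^{-1}\car_E(t_0)\prod_\omega\psi_\omega^{(\omega)}. \]
By \eqref{e.tri}, $\prod_\omega f_\omega(x_\omega)^{(\omega)}=\prod_\omega\bigl(\rho(t_\omega)\,(f_\omega/F)(x_\omega)\bigr)^{(\omega)}$. On $E$, the indicator $\car_E(t_\omega)$ does not depend on $\omega$. Compare the two products factor by factor and average over the block. By \eqref{e.lln} and \eqref{e.unif}, $\Psi^\flat$ differs from $\prod_\omega f_\omega(x_\omega)^{(\omega)}$ by $O_m(\varepsilon)$ almost everywhere on $E$. (The limit $\Psi^\flat$ exists because the blocks are exchangeable.)
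\end{proof}

\section{The Structure Theorem}\label{s.main}

In this section we identify the relative eigenfunctions of finite order over a pro-elementary system. We first descend to a finite stage of the inverse limit. We write $e(t)=e^{2\pi it}$, and $\partial r=\sum_\omega(-1)^{|\omega|}r(x_\omega)$ for a real function $r$.

\begin{proposition}\label{p.descent}
Let $X$ be ergodic with a pro-elementary factor $Y=\varprojlim Y_n$, and suppose that every finite quotient of $G$ is a topological factor of some $Y_n$. Let $F$ be a relative eigenfunction over $Y$ with $\sn F_m>0$. Then there are $n$ and a $Y$-measurable unimodular function $u$ such that $uF$ is a relative eigenfunction over $Y_n$.
\end{proposition}

\begin{proof}
Take $E=E_H$ from Proposition \ref{p.virtual}(a), and the unit column vector $\xi=(f_1,\dots,f_r)$ from Proposition \ref{p.bundle}(a). Let $\cY_n$ denote the full $m$-array of $Y_n$. Fix a finite set $\Sigma$ of generators of $G$, and an $\varepsilon>0$ that is small in terms of $m$. By Proposition \ref{p.bundle} we can choose $n$ such that $G/H$ is a factor of $Y_n$ and
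\begin{itemize}
\item the matrices $\xi\xi^*$ and $(\xi\circ g)\xi^*$, for $g\in\Sigma$, are uniformly within $\varepsilon$ of $Y_n$-measurable functions;
\item on $E$, the tensor $\bigotimes_\omega\xi(x_\omega)^{(\omega)}$ is uniformly within $\varepsilon$ of a $\cY_n$-measurable function.
\end{itemize}
Since $\xi\xi^*$ is a projection of rank one, there is a $Y_n$-measurable unit vector $v$ such that $|\xi-F'v|=O(\varepsilon)$, where $F'$ is the phase of $\langle\xi,v\rangle$. Note that $F'/F$ is $Y$-measurable. It follows that $(F'\circ g)/F'$ for $g\in\Sigma$, and $\Delta F'$ on $E$, are uniformly within $O_m(\varepsilon)$ of functions measurable with respect to $Y_n$ and $\cY_n$, respectively. Taking logarithms and subtracting conditional means, we can write
\[ (F'\circ g)/F'=\tau_g\,e(r_g)\quad(g\in\Sigma),\qquad\Delta F'=\rho'\,e(R)\quad\text{on }E. \]
Here $\tau_g$ is $Y_n$-measurable and $\rho'$ is $\cY_n$-measurable. The real functions $r_g$ and $R$ are $O_m(\varepsilon)$, are measurable with respect to $Y$ and $\cY$, and satisfy $\E(r_g|Y_n)=0$ and $\E(R|\cY_n)=0$.

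Compute $(\Delta F')\circ g/\Delta F'$ from both formulas. This shows that the function $R\circ g-R-\partial r_g$ on $E$ is $\cY_n$-measurable modulo $1$. Being small, it is $\cY_n$-measurable. By Lemma \ref{l.array}(c) its conditional expectation on $\cY_n$ is zero. Therefore
\[ \partial r_g=R\circ g-R\quad\text{on }E. \]
Apply $\E_E(\cdot\,|\,x_0)$. By Lemmas \ref{l.index}(a) and \ref{l.factor}(d), given $E$ and $x_0$, each vertex $x_\omega$ with $\omega\ne0$ is equidistributed on a fibre over $G/H$. On such a fibre $r_g$ has mean zero. So $r_g=\varphi\circ g-\varphi$ for the $Y$-measurable function $\varphi=\E_E(R|x_0)$. Hence $F''=F'e(-\varphi)$ satisfies $F''\circ g=\tau_gF''$ for all $g\in\Sigma$, and so it is a relative eigenfunction over $Y_n$.
\end{proof}

\begin{proposition}\label{p.nil}
Let $X$ be an ergodic $H$-system of order $k$. Suppose that it is generated by a connected elementary factor $Y=C\times N$ and one relative eigenfunction $F$ over $Y$. Then $X$ is a factor of an elementary system.
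\end{proposition}

\begin{proof}
Let $N$ be $s$-step and fix $m>\max(k,2s)$. Then $\sn F_m>0$. By Proposition \ref{p.virtual}(b) we can apply Proposition \ref{p.bundle} with $E$ the whole array.

\smallskip\noindent
\emph{Step 1: A circle bundle.} Let $W$ be the set of pairs $(y,\ell)$, where $y\in Y$ and $\ell$ is a linear functional on $\cL$ with $\ell(f)\ol{\ell(f')}=(f\ol{f'})(y)$ for all $f,f'$. By Proposition \ref{p.bundle}(a) this is a principal circle bundle over $Y$, on which $H$ acts by bundle homeomorphisms. Evaluation defines an equivariant measurable map $X\to W$, through which $F$ factors. So $X$ is isomorphic to $W$ with some ergodic measure.

Over the space of $m$-cubes of $Y$, form the circle bundle $\Delta W=\bigotimes_\omega W_{y_\omega}^{(\omega)}$. By Propositions \ref{p.bundle}(b) and \ref{p.conn}(c), each product $\prod_\omega f_\omega(x_\omega)^{(\omega)}$ with $f_\omega\in\cL$ is a continuous function of the cube in $Y$. In other words, $\Delta W$ has a continuous $H$-invariant section.

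\smallskip\noindent
\emph{Step 2: An affine action on the bundle.} Let $\wt H$ be a finitely generated free group mapping onto $H$. Lift its action to $\wt Y=\wt C\times N$, where $\wt C$ is the universal cover of $C$. The compact group $\wt C$ is $2$-connected. Hence the pullback of $W$ to $\wt Y$ has the form $\wt C\times\wt N$ for a principal circle bundle $\wt N\to N$, whose class is fixed by $\wt H$. By (N2), $\wt N=\wt L/\wt\Lambda$ for a central extension $\wt L$ of $L$ by $\R$, and each free generator $h$ lifts to an affine bundle map $\wt h$ of $\wt N$.

The given action of $h$ on $\wt C\times\wt N$ differs from the product action defined by $\wt h$ by a continuous function $\wt Y\to\T$. This function is a character of $N$ times $e(r_h)$, with $r_h$ real and continuous. Multiplication by a character is an affine bundle map, and we absorb it into $\wt h$. As $\wt H$ is free, $h\mapsto\wt h$ extends to an action, and $r$ extends to a real cocycle. The linear parts fix the central $\R$ and are unipotent on $L$. Thus $\wt N$ is a nilsystem, and the given action is the product action twisted by $e(r)$.

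\smallskip\noindent
\emph{Step 3: Removing the twist.} Let $\wt\fl_j$ be the preimage of $\fl_j$ for $j<m$, let $\wt\fl_m=0$, and let $A=\{0,1\}^m$. Since $m>2s$, the space $\sum_J\wt\fl_{|J|}\otimes F_J$ is a Lie algebra. The corresponding subnilmanifold of $\wt N^A$ is invariant under the maps $\wt h$ and projects onto $N_A$. By (N3) its lattice maps onto that of $N_A$. So it meets each fibre $\T^A$ in exactly one coset of the kernel of $z\mapsto\prod_\omega z_\omega^{(\omega)}$. It therefore defines a continuous section of $\Delta W$ over the cubes of $\wt Y$ which is invariant under the product action.

The quotient of our two sections is a continuous $\T$-valued function $\Phi$ on the cubes of $\wt Y$ with
\[ (\Phi\circ h)/\Phi=e(\partial r_h)\qquad(h\in\wt H). \]
By Proposition \ref{p.conn}(a) this cube space is homeomorphic to $\wt C^{m+1}\times N_A$. So $\Phi=\chi\,e(\varphi)$, where $\chi$ is a character of $N_A$ and $\varphi$ is real and continuous. Now $(\chi\circ h)/\chi$ is a constant times a character, and it has a continuous logarithm. Hence it is constant. By connectedness, $\partial r_h-(\varphi\circ h-\varphi)$ is constant as well. Conditioning on the root gives
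\[ r_h=\varphi_0\circ h-\varphi_0+\kappa_h, \]
where $\varphi_0=\E(\varphi|x_0)$ is continuous and $\kappa\colon\wt H\to\R$ is a homomorphism. Conjugate by $e(\varphi_0)$ and absorb $e(\kappa_h)$ into $\wt h$. Then the given action on $\wt C\times\wt N$ is the product of a rotation and a nilsystem. Since $\wt C\times\wt N\to W$ is a finite normal covering, Lemma \ref{l.ele}(b) completes the proof.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{t.main}
Let $G$ be a finitely generated group and let $k\ge1$. For an ergodic $G$-system $X$ the following assertions are equivalent.
\begin{enumerate}[\upshape(i)]
\item $X$ has order $k$.
\item $X$ is a factor of an inverse limit of systems $G\times_H(C\times N)$, where $H$ has finite index in $G$, $C$ is an ergodic rotation of $H$ on a compact connected semisimple Lie group, and $N$ is an ergodic $k$-step nilsystem of $H$.
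\end{enumerate}
In particular, the factor $\cZ_k$ of every ergodic $G$-system is as in \textup{(ii)}.
\end{theorem}

\begin{proof}
By Lemma \ref{l.ele}(a) and Corollary \ref{c.step}, it remains to show that a system of order $k$ is a factor of some pro-elementary system. The class of such factors is closed under countable ergodic joinings: lift the joining relatively independently and take an ergodic component. We use induction on $k$.

Let $k=1$. By Proposition \ref{p.abelian}(a), $X$ is a factor of a rotation on a compact group, which is an inverse limit of rotations on compact Lie groups $K$. Each of these is induced from its identity component $K^0$. The group $K^0$ is a finite quotient of the product of a semisimple group and a torus. A free group mapping onto the stabilizer of $K^0$ acts on this product, and Lemma \ref{l.ele}(b) applies.

Let $k\ge2$, and take $X'$ from Proposition \ref{p.abelian}(b). It is generated by $Y'=\cZ_{k-1}(X')$ and countably many relative eigenfunctions $F$ over $Y'$, which come from the characters of the structure group. By induction, $Y'$ is a factor of a $(k-1)$-step pro-elementary system $Y=\varprojlim Y_n$. We may join all finite quotients of $G$ to $Y$. Let $X''$ be an ergodic joining of $X'$ and $Y$ over $Y'$. It has order $k$, so $\sn F_{k+1}>0$ for each $F$.

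By Proposition \ref{p.descent}, some $uF$ is a relative eigenfunction over some $Y_n=G\times_H(C\times N)$. Let $X_F$ be the factor generated by $Y_n$ and $uF$. It is induced from its part over $C\times N$, which is an ergodic $H$-system of order $k$ by Lemma \ref{l.index}(b). Proposition \ref{p.nil} shows that $X_F$ is a factor of an elementary system. Since $Y$ and the factors $X_F$ generate $X''$, the proof is complete.
\end{proof}

\begin{corollary}\label{c.collapse}
For a finitely generated group $G$ the following assertions are equivalent.
\begin{enumerate}[\upshape(i)]
\item No subgroup of finite index in $G$ maps onto $\Z$.
\item In every ergodic $G$-system, all $\cZ_k$ with $k\ge1$ equal the Kronecker factor.
\item In every ergodic $G$-system, $\cZ_2$ equals the Kronecker factor.
\end{enumerate}
\end{corollary}

\begin{proof}
Under (i), all nilpotent quotients of subgroups of finite index are finite. So every ergodic nilsystem is a point, and (ii) follows from Theorem \ref{t.main}. Clearly (ii) implies (iii). If $H$ has finite index and maps onto $\Z$, induce the skew shift $(x,y)\mapsto(x+\alpha,y+x)$ with irrational $\alpha$. By Proposition \ref{p.conn}(d) this violates (iii).
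\end{proof}

Condition (i) holds, for example, for all finitely generated torsion groups, amenable or not, and for groups with property (T).

\begin{remark}
Finite generation cannot be dropped from Theorem \ref{t.main}. For $G=\bigoplus_\N\Z/p\Z$ all elementary systems are finite, whereas $\cZ_2$ can exceed the Kronecker factor; see \cite{BTZ}. We do not treat infinitely generated groups, for which a description would have to involve nilspaces. Also, the theorem describes $\cZ_k$ as a factor of the model systems, and we have not classified these factors. Already for $k=1$ they include homogeneous spaces such as spheres.
\end{remark}

\section{Multiple Correlations}\label{s.cor}

In this section we apply Theorem \ref{t.main} to the functions \eqref{e.corr}. Fix $d\ge1$.

\begin{definition}
A \textbf{generalized $d$-step nilsequence} on $G$ is a uniform limit of functions $g\mapsto\varphi(gy)$, where $y$ is a point of a $d$-step elementary system and $\varphi$ is continuous. For a probability measure $\nu$ on $G$ put
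\[ A_nu(t)=\frac1n\sum_{i=1}^n\sum_{g\in G}\nu^{*i}(g)\,u(gt). \]
A bounded function $u$ on $G$ is \textbf{null} if $A_n|u|\to0$ uniformly for every $\nu$ whose support generates $G$.
\end{definition}

Fix such a $\nu$. A mean $\mm$ on $\ell^\infty(G)$ is \textbf{stationary} if $\mm(u)=\sum_h\nu(h)\mm(u(h\,\cdot))$ for all $u$. Limit points of the functionals $u\mapsto A_nu(t_n)$ are stationary. So all stationary means agree on $u$ if and only if $A_nu$ converges uniformly to a constant. In particular, if $G$ is amenable and $u$ is null, the averages of $|u|$ tend to zero along every left F{\o}lner sequence. By the strict convexity of $\Ell2$,
\begin{equation}\label{e.stiff}
\begin{gathered}
\text{a stationary measure with bounded density}\\
\text{with respect to an invariant one is invariant.}
\end{gathered}
\end{equation}

By Lemma \ref{l.ele}(a), the generalized $d$-step nilsequences form a $C^*$-algebra $\cN$. Its Gelfand space $\fN$ is an inverse limit of elementary systems, and so it is minimal and uniquely ergodic.

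Write $T^g_{(i,j]}=T^g_{i+1}\cdots T_j^g$. For $0\le j\le d$ let $\cC_j$ be the set of all functions
\[ c(g)=\int\prod_{i=0}^jf_i\circ T^g_{(0,i]}\,d\mu,\qquad|f_i|\le1, \]
arising from any $j$ commuting actions. Passing to the joint distribution of the translates of the $f_i$, we may take $X$ compact and the $f_i$ continuous. This also shows that $\cC_j$ is closed under pointwise limits. Product systems show that it is closed under multiplication. Moreover, $c(h\,\cdot)$ arises by replacing each $f_i$ with $f_i\circ T^h_{(0,i]}$, and $c\in\cC_{j-1}$ if $f_0=1$. Accordingly, we let $h\in G$ act on $X^{j+1}$ by $T^h_{(0,0]}\times\dots\times T^h_{(0,j]}$. This fixes the coordinate $x_0$.

\begin{lemma}\label{l.mean}
On the products $\psi c$ with $\psi\in\cN$ and $c\in\cC_j$, all stationary means agree and are left invariant.
\end{lemma}

\begin{proof}
Let $j=0$. An elementary system arises from a finite set by successive compact group extensions, with groups $C$ and tori. Suppose that a stationary measure on such an extension projects to an invariant measure. After smoothing along the fibres it is invariant by \eqref{e.stiff}, and hence it is invariant itself. So $\fN$ has only one stationary measure.

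Let $j\ge1$, and let $\mm$ be stationary. The formula $\psi\otimes f_0\otimes\dots\otimes f_j\mapsto\mm(\psi c)$ defines a stationary measure $\lambda$ on $\fN\times X^{j+1}$. Its marginal $\lambda'$ without the coordinate $x_0$ is invariant by induction. For $f_0\ge0$ the marginal of $f_0\lambda$ is stationary and has bounded density with respect to $\lambda'$. So $\lambda$ is invariant by \eqref{e.stiff}, and $\mm$ is left invariant on $\cN\cdot\cC_j$.

For uniqueness fix the actions. Let $\mathcal V$ be the closed subspace of those $f_j\in\Ell2$ for which the stationary means agree, whatever $\psi\in\cN$ and $f_0,\dots,f_{j-1}\in\Ell\infty$ are. We have $\mm(\psi c)=\int f_jD\,d\mu$ for the weak mean
\[ D=\mm_g\Bigl(\psi(g)\prod_{i<j}f_i\circ T_{(i,j]}^{g^{-1}}\Bigr). \]
The set of all such $D$ is closed under conjugation, and $\mathcal V$ contains its orthogonal complement. So it suffices to show that $D\in\mathcal V$. Left invariance allows the substitution $g\mapsto hg$, which gives
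\[ D\circ T^h_{(0,j]}=\mm_g\Bigl(\psi(hg)\prod_{i<j}f_i\circ T_{(i,j]}^{g^{-1}}\circ T^h_{(0,i]}\Bigr). \]
View $\mm$ as a measure on $\beta G$. Then a correlation function whose last entry is $D$ has the form $h\mapsto\int_{\beta G}\psi_q(h)c_q(h)\,d\mm(q)$. Here $\psi_q\in\cN$ is a pointwise limit of right translates of $\psi$, and $c_q\in\cC_{j-1}$. Multiply by an element of $\cN$, apply $A_n$, and evaluate at any $t_n\in G$. By induction and dominated convergence the result converges to a limit that does not depend on $(t_n)$. Hence $D\in\mathcal V$.
\end{proof}

\begin{theorem}\label{t.corr}
Let $T_1,\dots,T_d$ be commuting measure-preserving actions of a finitely generated group $G$ on a probability space, and let $f_0,\dots,f_d$ be bounded measurable functions. Then the function \eqref{e.corr} is the sum of a generalized $d$-step nilsequence and a null function.
\end{theorem}

\begin{proof}
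Let $\Omega$ be the Gelfand space of the algebra generated by $\cN$ and $\cC_d$, and let $\pi\colon\Omega\to\fN$ be the factor map. By Lemma \ref{l.mean}, $\Omega$ has a unique stationary measure $\mm$, which is invariant and ergodic. Every minimal set carries a stationary measure. So the support $M$ of $\mm$ is the only minimal set, and it does not depend on $\nu$. It suffices to prove that each $c\in\cC_d$ agrees on $M$ with an element of $\cN$.

\smallskip\noindent
\emph{Step 1: The factor of $(\Omega,\mm)$ generated by $c$ has order $d$.} We claim that $|\int fc\,d\mm|\le\sn f_{j+1}$ for $c\in\cC_j$ and $f\in\Ell\infty(\mm)$; the seminorm is computed in any separable factor containing $f$. This is clear for $j=0$. For $j\ge1$ the expression $\int fc\,d\mm$ defines an invariant measure on $\Omega\times X^{j+1}$, and $f_0$ is an invariant function there. Hence
\[ \Bigl|\int fc\,d\mm\Bigr|^2\le\|\E(f\otimes f_1\otimes\dots\otimes f_j\,|\,\cI)\|_2^2=\Mean_h\int f\cdot\ol{f\circ h}\cdot c_h\,d\mm \]
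with $c_h\in\cC_{j-1}$. The claim follows by induction from H\"older's inequality and Lemma \ref{l.factor}(c). By Lemma \ref{l.factor}(a), $c$ is $\cZ_d$-measurable.

\smallskip\noindent
\emph{Step 2: The function $c$ agrees almost everywhere with a function on $\fN$.} By Theorem \ref{t.main}, the factor from Step 1 is a factor of a $d$-step pro-elementary system $Y$. Take an ergodic joining of $\Omega$ and $Y$ over it. By Lemma \ref{l.ele}(a), its marginal on $\fN\times Y$ lives on a minimal set. This set contains a point $(\mathfrak e,y)$, where $\mathfrak e\in\fN$ is evaluation at the identity of $G$. All functions $g\mapsto\varphi(gy)$ with $\varphi\in\Ce(Y)$ belong to $\cN$. So the minimal set is the graph of a map $\fN\to Y$, which proves the assertion.

\smallskip\noindent
\emph{Step 3: Continuity.} We show by induction on $j$ that each $c\in\cC_j$ is constant on the fibres of $\pi\colon M\to\fN$. This is trivial for $j=0$. For $j\ge1$, evaluating correlation functions at $z\in M$ defines a measure $\lambda_z$ on $X^{j+1}$, continuously and equivariantly in $z$. By induction its marginal $\lambda'_z$ without the coordinate $x_0$ depends only on $\pi(z)$. Put
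\[ \xi_z=\E_{\lambda_z}(f_0\,|\,x_1,\dots,x_j)\in\Ell2(\lambda'_z). \]
For continuous $\Phi$ on $X^j$, the numbers $\langle\xi_z,\Phi\rangle$ and $\|\Phi\|_{\Ell2(\lambda'_z)}$ are continuous in $z$. So $\|\xi_z\|$ is lower semicontinuous. It is also invariant, and hence constant on the minimal set $M$. Consequently $\|\xi_z-\Phi\|$ is continuous in $z$. Therefore $\|\xi_z-\xi_{z'}\|$ is a continuous invariant pseudometric on the pairs with $\pi(z)=\pi(z')$.

Identifying points at distance zero yields a minimal isometric extension $M'\to\fN$ through which $c$ factors. The fibres of such an extension carry a continuous equivariant family of probability measures of full support \cite{Gla75}. Integrating them gives an invariant measure on $M'$. It lifts to a stationary measure on $M$, so it is the image of $\mm$. The variance of $c$ along the fibres is a continuous function on $\fN$, and it vanishes almost everywhere by Step 2. So it vanishes everywhere, and $c$ is constant on the fibres.
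\end{proof}

For $G=\Z$ this recovers Leng's theorem \cite{Len}. At the other extreme we obtain the following.

\begin{corollary}
Let $G$ be a finitely generated group in which no subgroup of finite index maps onto $\Z$. Then every function \eqref{e.corr}, of any length $d$, is the sum of a Bohr almost periodic function and a null function.
\end{corollary}

\begin{proof}
As in Corollary \ref{c.collapse}, every elementary system has the form $G\times_HC$ and is therefore isometric.
\end{proof}

\appendix
\section{Background}\label{s.app}

We list the facts about a nilmanifold $N=L/\Lambda$ that were used above; see \cite{Rag,HKb,Lei1}. A \textbf{character} of $N$ is a function $e\circ\eta$, where $\eta\colon L\to\R$ is a continuous homomorphism with $\eta(\Lambda)\subseteq\Z$.

\begin{enumerate}[(N1)]
\item In a nilsystem of a finitely generated group, every orbit closure is minimal and uniquely ergodic. It is a finite union of subnilmanifolds $xS\Lambda$ with $S$ connected and rational. A connected orbit closure remains minimal under subgroups of finite index.

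\item Every continuous function $N\to\T$ is a character times $e(r)$ with $r$ real and continuous. Principal circle bundles over $N$ are classified by $H^2(\Lambda;\Z)$. The bundle belonging to a central extension $\wt\Lambda$ of $\Lambda$ by $\Z$ is $\wt L/\wt\Lambda$, where $\wt L$ is the Mal'cev completion. An automorphism of $\Lambda$ which fixes the class lifts to an automorphism of $\wt\Lambda$ fixing $\Z$, and so to $\wt L$.

\item For a rational filtration $(L_j)$ and $A=\{0,1\}^m$, each element of $\exp\fl_A$ is uniquely an ordered product, over $J\subseteq\{1,\dots,m\}$, of elements of $L_{|J|}$ placed on the face $\{\omega:\omega_j=1\text{ for }j\in J\}$. It lies in $\Lambda^A$ if and only if all these elements lie in $\Lambda$. If $L_m$ is trivial, then each vertex of a point of $N_A$ is determined by the others.
\end{enumerate}

We also need the following description of generic orbits, cf.\ \cite{Lei2}, and include a proof.

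\begin{lemma}\label{l.generic}
Let $N$ be a nilsystem of a finitely generated group $H$. Then there are a connected rational normal subgroup $S$ of $L$ and a subgroup $H'$ of finite index with the following properties. The group $H'$ acts trivially on $S\backslash N$, and almost every orbit of $S$ is ergodic for every subgroup of finite index in $H'$.
\end{lemma}

\begin{proof}
By (N1), for each $x\in L$ there are $S$ and $H'$ such that $xS\Lambda$ is the closure of the $H'$-orbit of $x\Lambda$. Thus $x^{-1}a_h\theta_h(x)\in S\lambda_h$ for finitely many generators $h$ of $H'$ (including their inverses) and suitable $\lambda_h\in\Lambda$, where $\lambda_h\theta_h(S)\lambda_h^{-1}=S$. There are countably many possible data $(S,H',(\lambda_h))$, and each imposes an algebraic condition on $x$. So for almost every $x$ the condition given by its data holds on all of $L$. Then every set $yS\Lambda$ is $H'$-invariant. Comparing two such $x$ shows that they have the same $S$.

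It remains to show that $S$ is normal. Let $S_0$ be the largest normal subgroup of $L$ contained in $S$; it is connected and rational. Put $t_h(x)=a_h\theta_h(x)a_h^{-1}$. The conditions at $x$ and at $1$ give $x^{-1}t_h(x)\in S$. As $x$ ranges over $L$, these elements generate a normal subgroup. Hence $t_h$ is trivial on $L/S_0$.

In this quotient, therefore, $h$ acts as right multiplication by $a_h$, and $a_h$ normalizes the lattice. The product of the centre and the lattice has finite index in the normalizer. So a subgroup of finite index in $H'$ acts by central translations. It follows that $S/S_0$ is central, and hence that $S=S_0$.
\end{proof}

\end{document}
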